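\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage{mathptmx}
\usepackage[margin=1.1in]{geometry}

\newcommand{\M}{{\cal M}}
\newcommand{\MP}{{\cal M}_{\rm MP}}
\newcommand{\F}{{\cal F}}
\newcommand{\GG}{{\cal G}}
\newcommand{\PP}{{\cal P}}
\newcommand{\X}{{\bf X}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Natural}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand\qed{\hfill\hbox{\rlap{$\sqcap$}$\sqcup$}\medskip}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Stochastic stability and the M\'ezard-Parisi structure\\ of spin distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the distribution of spins of an asymptotic Gibbs measure is a mixture of M\'ezard-Parisi laws if and only if it is stochastically stable under the addition of clauses. The representation is exact and allows full replica symmetry breaking. Its order parameter is a filtration together with one spin. Stability can be enforced for an arbitrary Hamiltonian by a perturbation whose size diverges arbitrarily slowly, and no cavity equations are used. As an application, we prove the M\'ezard-Parisi formula, with a minimizing order parameter, for the spin glass and the hard-core model on random regular graphs. This gives a formula for the independence ratio in every degree.
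\end{abstract}
\vspace{0.3cm}
Key words: spin glasses, diluted models, exchangeability, stochastic stability.\\
Mathematics Subject Classification (2020): 60K35, 60G09, 82B44

\section{Introduction}

A mean field spin glass is given by a random Hamiltonian $H_N$ on $\Omega^N$, for a finite set of spins $\Omega$, and its Gibbs measure $G_N\propto \exp H_N$. In a diluted model, $H_N$ is a sum of order $N$ clauses, each involving a bounded number of spins. One example is the random $K$-sat model. Another is
\begin{equation}
H_N(\sigma)=\beta\sum_{\{i,j\}\in E} J_{ij}\sigma_i\sigma_j,\qquad \sigma\in\{-1,+1\}^N,
\label{Ham}
\end{equation}
where $E$ is the edge set of a random $\Delta$-regular graph and the $J_{ij}$ are i.i.d.\ standard Gaussian. This is the model for which M\'ezard and Parisi \cite{MP} formulated their ansatz. It predicts that replicas are organized along a tree weighted by the Ruelle probability cascades (RPC) \cite{Ruelle} and that, given the tree, different sites are independent copies of one branching process.

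Panchenko \cite{HEPS} proved that, under the Ghirlanda-Guerra identities \cite{GG}, the spins in the pure states $\alpha\in\Natural^r$ are hierarchically exchangeable and independent of the weights. By the representation of Austin and Panchenko \cite{AP}, the magnetizations can then be generated as
\begin{equation}
m_i^\alpha=h\bigl(\omega_*,(\omega_\beta)_{\beta\in p(\alpha)},\omega_*^i,(\omega_\beta^i)_{\beta\in p(\alpha)}\bigr).
\label{HE}
\end{equation}
Here $p(\alpha)$ is the path from the root $*$ to $\alpha$, root excluded, and all the $\omega$'s are i.i.d.\ uniform on $[0,1]$. The problem left in \cite{HEPS} was to remove the variables $\omega_\beta$, which are shared by all sites.

This was done in \cite{rRSB} when the overlap takes finitely many values, using a perturbation of order $N$ and the cavity equations of the perturbed model. Recently Panchenko \cite{MP26} proved an approximate version for all overlap distributions, again with a perturbation of order $N$ and the cavity equations. He deduced the M\'ezard-Parisi formula for the $K$-sat and even $p$-spin models with Poisson degrees, matching the bounds of \cite{FL,PT}; see \cite{Potts,Zero} for extensions. An independent proof of the formula for even arity was given by OpenAI \cite{OAI}. There the system is coupled to an auxiliary hierarchy of finite depth, and the multi-overlaps are shown to concentrate, on average over the branching depths, as the depth grows. That argument does not construct a limiting Gibbs state or a minimizer.

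In this paper we give a necessary and sufficient condition for the M\'ezard-Parisi structure. The condition makes no reference to a Hamiltonian, and it yields one exact representation in place of a sequence of approximate ones.

Let $\M$ be the set of laws of $\Omega$-valued arrays $(\sigma_i^\ell)_{i,\ell\geq1}$ that are invariant under finite permutations of the sites $i$ and of the replicas $\ell$. It is convex, and compact in the weak topology. Under $\mu\in\M$, the replicas $\sigma^\ell\in\Omega^\Natural$ are i.i.d.\ samples from a random probability measure $G$ whose law is invariant under permutations of the sites \cite{Austin}. We call $G$ the \emph{asymptotic Gibbs measure}, say that it generates $\mu$, and write $\la\cdot\ra$ for its average.

A \emph{clause} is a function $\theta:\Omega^d\to\Reals$ for some $d\geq1$. Let $T_\theta\mu\in\M$ be the law generated by the measure
$$
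\frac{\exp\theta(\sigma_1,\ldots,\sigma_d)}{\la\exp\theta\ra}\,G(d\sigma)
$$
after the first $d$ sites are deleted. We call $\mu$ \emph{stable} if
\begin{equation}
T_\theta\mu=\mu\quad\mbox{for all clauses }\theta.
\label{stable}
\end{equation}
This is a diluted form of the stochastic stability of Aizenman and Contucci \cite{AC}. Invariance under the clauses of a given model was introduced in \cite{Pspins}.

Next we define the M\'ezard-Parisi laws. By a \emph{tree} we mean a finite rooted tree with labelled leaves in which every internal vertex $b$ has $k_b\geq2$ children and a time $t_b\in[0,1)$, the times increasing strictly away from the root. Let $U_n$ be the random tree on the leaves $1,\ldots,n$ that has a given shape and given times with probability
\begin{equation}
\frac{1}{(n-1)!}\prod_b (k_b-2)!\,t_b^{k_b-2}\,dt_b.
\label{BS}
\end{equation}
Note that this density is bounded. These trees are consistent in $n$, and they form the Bolthausen-Sznitman coalescent in the time scale $t=e^{-\tau}$. Let $U_{\ell,\ell'}$ be the time of the last common ancestor of $\ell$ and $\ell'$. For $0=\zeta_{-1}<\zeta_0<\ldots<\zeta_r=1$, the indices $p$ defined by $U_{\ell,\ell'}\in[\zeta_{p-1},\zeta_p)$ are jointly distributed as the branching depths of a sample from the RPC weights $(v_\alpha)_{\alpha\in\Natural^r}$ with parameters $\zeta_0,\ldots,\zeta_{r-1}$ \cite{BS}.

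An \emph{order parameter} $\nu$ is a probability space with a filtration $(\F_t)_{0\leq t<1}$ and an $\Omega$-valued random variable $X$. Write $\e_t=\e(\,\cdot\,|\F_t)$. Given a tree $A$ and functions $\chi=(\chi_\ell)$ on $\Omega$, define $\phi_A=\phi_A(\chi)$ recursively by
\begin{equation}
\phi_A=\chi_\ell(X)\ \mbox{ if $A$ is the leaf $\ell$},\qquad
\phi_A=\prod_{a\leq k}\e_t\,\phi_{A_a}\ \mbox{ otherwise},
\label{phi}
\end{equation}
where $t$ is the time of the root and $A_1,\ldots,A_k$ are the subtrees of its children. Then $\e\phi_A=\e\prod_\ell\chi_\ell(X^\ell)$ for copies $X^\ell$ of $X$ that share their history up to each branching time and are conditionally independent afterwards. The \emph{M\'ezard-Parisi law} $\mu_\nu\in\M$ is obtained by sampling the coalescent and then sampling such copies independently at every site:
\begin{equation}
\int\prod_{i\leq d}\prod_{\ell\leq n}\chi_{i,\ell}(\sigma_i^\ell)\,d\mu_\nu
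=\e_U\prod_{i\leq d}\e\,\phi_{U_n}(\chi_{i,\cdot}).
\label{MPlaw}
\end{equation}
Let $\MP$ be the set of these laws. If $\F_t=\sigma(\omega_0,\ldots,\omega_p)$ for $t\in[\zeta_{p-1},\zeta_p)$ and $X$ has conditional law $h(\omega_0,\ldots,\omega_r)$, we get the usual $r$-step replica symmetry breaking ($r$-RSB) ansatz. Martingale order parameters for full replica symmetry breaking on sparse graphs were proposed earlier by Concetti \cite{Concetti}. Our main result is the following.

\begin{theorem}\label{Th1}
The set $\MP$ is compact, and the finite-RSB laws are dense in it. A law $\mu\in\M$ is stable if and only if $\mu=\int\mu'\,\rho(d\mu')$ for some probability measure $\rho$ on $\MP$.
\end{theorem}

The choice of $\mu'$ plays the role of $\omega_*$ in (\ref{HE}). In terms of pure states, the proof gives the representation asked for in \cite{HEPS}, with a universal rate.

\begin{corollary}\label{Cor1}
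Let $\mu$ be stable and $r\geq1$. There is a measurable function $h$ from $[0,1]^{r+2}$ to the probability measures on $\Omega$ with the following property. Sample pure states $\alpha\in\Natural^r$ from the RPC with parameters $\zeta_p=(p+1)/(r+1)$. In the state $\alpha$, sample the spins independently with laws
\begin{equation}
m_i^\alpha=h\bigl(\omega_*,\omega_*^i,(\omega_\beta^i)_{\beta\in p(\alpha)}\bigr),
\label{MPh}
\end{equation}
where the $\omega$'s are independent of the weights. Then the law of any $d$ sites of $n$ replicas is within $C(n,d,\Omega)/\sqrt r$ in total variation of their law under $\mu$.
\end{corollary}

Stability can be enforced in any model. Enumerate the clauses with rational values as $(\theta_k)$, and fix $p_k>0$ with $\sum_kp_k(1+\|\theta_k\|_\infty)\leq1$. Given $s_N>0$, let $H_N^{\rm pert}$ contain, for each $k$, a Poisson number of copies of $\theta_k$ with mean $p_ks_N$, each placed on independent uniformly chosen sites. All these choices are independent of each other and of $H_N$. Let $\mu_N\in\M$ be the law of $(\sigma^\ell_{I_i})_{i,\ell\geq1}$, where the $\sigma^\ell$ are replicas from the Gibbs measure of $H_N+H_N^{\rm pert}$ and the $I_i$ are i.i.d.\ uniform sites. For models that are symmetric between sites, $(\mu_N)$ has the same limit points as the usual array $(\sigma_i^\ell)$.

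\begin{theorem}\label{Th2}
For any random Hamiltonians $H_N$ and any $s_N\to\infty$, every limit point of $(\mu_N)$ is a mixture of M\'ezard-Parisi laws. The perturbation changes $N^{-1}\e\log Z_N$, where $Z_N$ is the partition function, by at most $s_N/N$.
\end{theorem}

Let us compare this with \cite{HEPS} when $\Omega=\{-1,+1\}$. Under $\mu_\nu$, the law of large numbers shows that every multi-overlap is a deterministic function of the tree,
\begin{equation}
R_{1,\ldots,n}:=\lim_{d\to\infty}\frac1d\sum_{i\leq d}\sigma_i^1\cdots\sigma_i^n=\e\,\phi_{U_n},\qquad\mbox{where }\chi_\ell(x)=x.
\label{multi}
\end{equation}
In particular, $R_{\ell,\ell'}=q(U_{\ell,\ell'})$ for the nondecreasing function $q(t)=\e(\e_tX)^2$. The array $U$ satisfies the Ghirlanda-Guerra identities, and the spins of $n$ replicas depend on it only through $U_n$. So $\mu_\nu$ satisfies these identities with test functions of all spins, and the theorem of \cite{HEPS} holds for every component of a stable law. If $q$ is strictly increasing, (\ref{multi}) says that the multi-overlaps are functions of the overlaps.

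In \cite{rRSB,MP26} the tree is always that of the overlap $R$. This is impossible in our generality. Let $X$ be a symmetric sign and $\eta$ an independent fair coin in $\{0,1\}$. Let $\F_t$ be trivial for $t<1/3$, equal to $\sigma(\eta)$ for $1/3\leq t<2/3$, and equal to $\sigma(\eta,\eta X)$ afterwards. Then $\mu_\nu$ is stable and satisfies the Ghirlanda-Guerra identities, and $q(t)=\frac12{\rm I}(t\geq2/3)$. On the event $R_{1,2}=R_{3,4}=1/2$, $R_{1,3}=0$, the multi-overlap $R_{1,2,3,4}$ equals $1/4$ if $U_{1,3}<1/3$ and $1/2$ otherwise. Thus the overlap can miss a level of the hierarchy, and $U$ cannot be replaced by $R$ in Theorem \ref{Th1}.

Since Theorem \ref{Th1} does not use Poisson degrees, it applies to random regular graphs. For the spin glass (\ref{Ham}), define a vertex clause and an edge clause by
\begin{equation}
e^{\theta^{\rm v}}=\sum_{\eps=\pm1}\exp\Bigl(\beta\eps\sum_{j\leq\Delta}J_j\sigma_j\Bigr),\qquad e^{\theta^{\rm e}}=\exp(\beta J\sigma_1\sigma_2),
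\label{clSG}
\end{equation}
with independent standard Gaussian $J,J_j$. For the hard-core model, $Z_N=\sum_S\lambda^{|S|}$ is a sum over independent sets $S$. In this case take $\Omega=\{0,1\}$, $\kappa=\lambda/(1+\lambda)$ and
\begin{equation}
e^{\theta^{\rm v}}=1+\lambda\prod_{j\leq\Delta}(1-\kappa\sigma_j),\qquad e^{\theta^{\rm e}}=1-\kappa^2\sigma_1\sigma_2.
\label{clHC}
\end{equation}
In both cases let
$$
\PP(\mu)=\e\log\la e^{\theta^{\rm v}}\ra-\frac\Delta2\,\e\log\la e^{\theta^{\rm e}}\ra.
$$
On finite-RSB laws this is the M\'ezard-Parisi functional, with cavity occupation probabilities rescaled by $\kappa$ in the hard-core case.

\begin{theorem}\label{Th3}
For every $\Delta\geq3$ and all $\beta,\lambda>0$, the spin glass and the hard-core model on the random $\Delta$-regular graph satisfy
$$
\lim_{N\to\infty}\frac1N\e\log Z_N=\min_{\mu\in\MP}\PP(\mu)=\inf_{\mu\ \mbox{\scriptsize\rm finite-RSB}}\PP(\mu).
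$$
If $\PP_\lambda$ is the hard-core functional, the expected independence ratio converges to
$$
\inf_{\lambda>1}\ \min_{\mu\in\MP}\ \frac{\PP_\lambda(\mu)}{\log\lambda}.
$$
\end{theorem}

Coja-Oghlan and Perkins \cite{CP} expressed these free energies as minima over an implicitly defined set of invariant kernels, and we start from their formula. To our knowledge, the reduction to the M\'ezard-Parisi class is new. For sufficiently large $\Delta$, the independence ratio was determined by Ding, Sly and Sun \cite{DSS}.

The proof of Theorem \ref{Th1} uses several known ideas. That stability should force a cascade structure goes back to Arguin and Aizenman \cite{AA}. Auxiliary cascades with equally spaced parameters were used by Mourrat \cite{Mourrat} and, for diluted models, in \cite{OAI}. The differentiation rule on trees and the selection of a branching pattern by independent marks, both used in Lemma \ref{LemJ}, are as in \cite{OAI}. Our expressions are a version of the adapted functions of Hoover and Keisler \cite{HK}. The main new steps are Lemma \ref{LemChain}, which couples a stable law to a cascade without changing it, and Lemma \ref{LemKey}. The latter shows, by moving a single coin from one level to the next, that a clause inserted at one site is not felt at the others. It replaces the concentration estimates and the inductions on multi-overlaps of the earlier proofs.

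Section \ref{Sec2} explains how stability arises. Section \ref{Sec3} collects the facts about filtrations and cascades and proves the easier half of Theorem \ref{Th1}. The main estimates are in Section \ref{Sec4}. In Section \ref{Sec5} we pass to the limit and finish the proof of Theorem \ref{Th1}, and in Section \ref{Sec6} we prove Theorem \ref{Th3}.

\section{Stochastic stability}\label{Sec2}

Let $F$ be a function of finitely many spins of $n$ replicas, and let $F'$ be the same function with the sites shifted by $d$. Then
$$
\int F\,dT_\theta\mu=\e\,\frac{\la F'\exp\sum_{\ell\leq n}\theta(\sigma^\ell)\ra}{\la\exp\theta\ra^n}.
$$
Approximating $x^{-n}$ by polynomials shows that $T_\theta$ is a continuous affine map of $\M$. It is also continuous in $\theta$, uniformly in $\mu$. In the same way, $f_\theta(\mu):=\e\log\la e^\theta\ra$ is continuous and affine. Adding two clauses on disjoint sites in either order gives
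\begin{equation}
T_\theta T_{\theta'}=T_{\theta'}T_\theta,\qquad
f_\theta(\mu)+f_{\theta'}(T_\theta\mu)=f_{\theta'}(\mu)+f_\theta(T_{\theta'}\mu).
\label{commute}
\end{equation}
For a random clause with $\e\|\theta\|_\infty<\infty$, the symbols $T_\theta$ and $f_\theta$ will include the average over $\theta$. All the above properties persist.

\medskip\noindent
\textbf{Proof of Theorem \ref{Th2}, given Theorem \ref{Th1}.} The bound on the free energy follows from $\e\|H_N^{\rm pert}\|_\infty\leq s_N$. Because the sites $I_i$ are independent and uniform, $T_{\theta_k}\mu_N$ is exactly the law obtained when $H_N^{\rm pert}$ has one extra copy of $\theta_k$. A Poisson variable with mean $a$ and its shift by one are within $a^{-1/2}$ in total variation, so
$$
\|T_{\theta_k}\mu_N-\mu_N\|_{\rm TV}\leq(p_ks_N)^{-1/2}\to0.
$$
(This use of Poisson counts follows \cite{Pspins}.) By continuity, every limit point is fixed by all $T_{\theta_k}$, and hence is stable.
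\qed

\section{Filtrations and cascades}\label{Sec3}

A \emph{filtered array} $\X$ is a probability space with a filtration $(\F_t)_{0\leq t<1}$ and $\Omega$-valued random variables $(\sigma_i)_{i\geq1}$. An \emph{expression} $\phi(t)$, $t=(t_1,\ldots,t_k)$, is a formula built from the symbols $\chi(\sigma_i)$, where $\chi$ is the indicator of a subset of $\Omega$, by taking products and applying the operators $\e_{t_j}$. A time variable may be used more than once. In each filtered array, an expression has a value, which is a random variable in $[0,1]$. If the filtration is right-continuous, induction on the formula shows that this value is continuous in $L^2$ when all the times converge from the right.

We call $\X$ \emph{symmetric} if the joint law of all expressions is invariant under permutations of the sites. A symmetric $\X$ defines a law $\mu(\X)\in\M$ by
\begin{equation}
\int\prod_{i\leq d}\prod_{\ell\leq n}\chi_{i,\ell}(\sigma_i^\ell)\,d\mu(\X)=\e_U\,\e\,\phi_{U_n}^{\rm joint}.
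\label{muX}
\end{equation}
Here $\phi_A^{\rm joint}$ is given by the recursion (\ref{phi}) with $\prod_{i\leq d}\chi_{i,\ell}(\sigma_i)$ at the leaf $\ell$. If $\X$ consists of independent copies of an order parameter $\nu$, then $\mu(\X)=\mu_\nu$.

We will use a normal form for expressions. A \emph{factor} is either a symbol $\chi(\sigma_i)$, to which we assign the time $1$, or $\e_tY$, with time $t$, where $Y$ is a product of factors with times greater than $t$. Factors with time at most $t$ can be pulled out of $\e_t$, so every expression can be rewritten as a product of factors. The rewriting depends only on the order of the times, and it remains valid if a nondecreasing map is applied to all of them.

\begin{lemma}\label{LemRound}
Let $\GG_0\subseteq\ldots\subseteq\GG_L$ be $\sigma$-algebras with $\GG_j\subseteq\F_t\subseteq\GG_{j+1}$ for $j/L\leq t<(j+1)/L$. Let $\bar\phi(t)$ be the value of an expression in the filtration $\GG_{\lfloor Lt\rfloor}$. Then
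$$
\int_{[0,1)^k}\|\phi(t)-\bar\phi(t)\|_2\,dt\leq\frac{C}{\sqrt L},
$$
where $C$ depends only on the formula $\phi$.
\end{lemma}
\textbf{Proof.} Splitting the cube according to the order of the times, we can assume that $\phi$ is in normal form. Errors add up in a product. In a factor $\e_uY$, the expression $Y$ does not contain the variable $u$, and
$$
\bigl\|\e_uY-\e(\bar Y|\GG_{\lfloor Lu\rfloor})\bigr\|_2\leq\bigl\|\e_uY-\e(Y|\GG_{\lfloor Lu\rfloor})\bigr\|_2+\|Y-\bar Y\|_2.
$$
By orthogonality of martingale increments, the square of the first term on the right has integral in $u$ at most
$$
\frac1L\sum_{j<L}\bigl\|\e(Y|\GG_{j+1})-\e(Y|\GG_j)\bigr\|_2^2\leq\frac1L.
$$
The lemma follows by induction on the formula.
\qed

\begin{lemma}\label{LemComp}
For every sequence of filtered arrays there are a subsequence and a filtered array with a right-continuous filtration such that, for every expression, the functions $t\mapsto\e\phi(t)$ converge in $L^1(dt)$ to the corresponding function of the limit. If the arrays are symmetric, then the finite permutations of sites act on the limit by measure-preserving maps that preserve the filtration.
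\end{lemma}
\textbf{Proof.} The spins and the values of all expressions at rational times form a countable family of bounded variables. Pass to a subsequence along which their joint law converges, and realize the limit by the coordinates of the product space. For rational $q$, let $\GG_q$ be generated by the coordinates labelled $\e_{q'}\psi$ with $q'\leq q$, and let $\GG_1$ be the full $\sigma$-algebra.

The relations that define products pass to the limit. So do the relations $\e[(\psi-\e_q\psi)Z]=0$, where $Z$ is a finite product of generators of $\GG_q$. Hence the coordinate labelled $\e_q\psi$ is the conditional expectation of the coordinate $\psi$ given $\GG_q$. Put $\F_t=\bigcap_{q>t}\GG_q$. For each $L$, the expectations of expressions with times in $\{0,1/L,\ldots,(L-1)/L\}$ converge to those computed from $(\GG_{j/L})$. Lemma \ref{LemRound}, applied both along the sequence and in the limit, now gives the convergence in $L^1$. Permutations of sites act by permuting the coordinates, which gives the last claim.
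\qed

A finite filtration can be encoded by \emph{nested laws}. Given $\GG_0\subseteq\ldots\subseteq\GG_{L-1}$ and a spin $X$, let $\Lambda_{L-1}$ be the conditional law of $X$ given $\GG_{L-1}$, and let $\Lambda_j$ be the conditional law of $\Lambda_{j+1}$ given $\GG_j$. Then $(\Lambda_0,\ldots,\Lambda_{L-1},X)$ is a Markov chain in which each term is sampled from the previous one. Suppose that the conditional expectations in (\ref{phi}) are taken with respect to the $\GG_j$. By induction on $A$, if $j$ is at most the level of the root of $A$, then $\e(\phi_A|\GG_j)$ is a function of $\Lambda_j$, and it is the same function as in this Markov chain. The chain can be generated from i.i.d.\ uniform variables, one for each step. Therefore the filtration $\GG_{\lfloor Lt\rfloor}$ defines an $(L-1)$-RSB law.

More generally, a \emph{chain} with $L\geq2$ steps is a sequence $(x_0,\ldots,x_L)$ of random elements of standard Borel spaces, with the spins $\sigma_i$ being functions of $x_L$. It is a filtered array with $\F_t=\sigma(x_0,\ldots,x_{\lfloor Lt\rfloor})$. We write $\e_{[j]}$ for the conditional expectation given $x_0,\ldots,x_j$, call $j$ the \emph{level}, and put $m_j=j/L$.

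For a bounded function $\theta$ of the chain, define
\begin{equation}
\Phi_L=\theta,\qquad\Phi_{j-1}=\frac1{m_j}\log\e_{[j-1]}\exp m_j\Phi_j\quad(1\leq j\leq L).
\label{Phi}
\end{equation}
The \emph{tilted chain} has the same law of $x_0$, and its $j$th transition kernel is multiplied by $\exp m_j(\Phi_j-\Phi_{j-1})$. We write $\e^\theta$, $\e^\theta_{[j]}$ and $\phi^\theta$ for expectations and values of expressions in the tilted chain. Summation by parts shows that
\begin{equation}
\e^\theta_{[s]}Z=\e_{[s]}\Bigl[Z\exp\Bigl(\theta-m_s\Phi_s-\frac1L\sum_{j=s}^{L-1}\Phi_j\Bigr)\Bigr].
\label{density}
\end{equation}
The maps $\theta\mapsto\Phi_j$ are $1$-Lipschitz in the supremum norm. So the density in (\ref{density}) lies between $e^{\pm2\|\theta\|_\infty}$, and it changes by a factor between $e^{\pm2\|\theta-\theta'\|_\infty}$ when $\theta$ is replaced by $\theta'$. Backward induction in (\ref{Phi}) shows that tilting by $\theta$ and then by $\theta'$ is the same as tilting by $\theta+\theta'$.

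Let $(v_\alpha)_{\alpha\in\Natural^{L-1}}$ be the RPC with parameters $m_1,\ldots,m_{L-1}$. Independently of the weights, run the chain along this infinite tree, with conditionally independent continuations at the children of each vertex. Let $G_\alpha$ be the conditional law of the spins given the variables $x_0,\ldots,x_{L-1}$ on the path to $\alpha$. We use two standard facts.
\begin{enumerate}
\item[(i)] For a symmetric chain $\X$, the random measure $\sum_\alpha v_\alpha G_\alpha$ generates $\mu(\X)$. This is the relation between $U$ and the RPC recalled after (\ref{BS}).
\item[(ii)] Let $G_\alpha^\theta$ be the unnormalized measure $\e_{[L-1]}[e^\theta\,{\rm I}(\sigma\in\cdot\,)]$, evaluated on the path to $\alpha$. After normalization, $\sum_\alpha v_\alpha G_\alpha^\theta$ has the same law as the measure $\sum_\alpha v_\alpha G_\alpha$ built from the tilted chain. This is the Bolthausen-Sznitman invariance (\cite{BS}; Theorem 4.4 in \cite{SKmodel}).
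\end{enumerate}

\begin{lemma}\label{LemEasy}
The set $\MP$ is compact, the finite-RSB laws are dense in it, and every mixture of its elements is stable.
\end{lemma}
\textbf{Proof.} The density (\ref{BS}) is bounded. Hence compactness follows from (\ref{MPlaw}) and Lemma \ref{LemComp}, applied with all $\sigma_i=X$. Lemma \ref{LemRound} with $\GG_j=\F_{j/L}$ for $j<L$ shows that $\mu_\nu$ is a limit of finite-RSB laws with parameters $m_j$.

Such a law comes from a chain made of independent copies, one for each site, of a chain of nested laws. If we tilt by a clause $\theta(\sigma_1,\ldots,\sigma_d)$, the functions $\Phi_j$ depend only on the first $d$ copies, so the other copies keep their law. By (i) and (ii), the law is fixed by $T_\theta$. Since $T_\theta$ is continuous and affine, it fixes $\MP$ and all mixtures.
\qed

\section{At the level of chains}\label{Sec4}

In this section $\mu$ is a stable law. An expression is called \emph{outer} if it does not involve the site $1$. Constants $C$ depend only on the lengths of the expressions and the sizes of the trees involved.

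A \emph{marked clause} is a function $\theta$ with $\|\theta\|_\infty\leq1$ of $\sigma_1$ and of $L$ signs at each of the levels $0,\ldots,L$. To \emph{insert} it into a chain, we append to each $x_j$ its $L$ signs, chosen symmetric and independent of everything else, and then tilt by $\theta$. The norm $\|\cdot\|_2$ always refers to the chain with the signs appended but not yet tilted.

\begin{lemma}\label{LemChain}
For every $L\geq2$ there is a symmetric chain $\X_L$ with $L$ steps such that $\mu(\X_L)=\mu$ and, for all marked clauses $\theta$ and outer expressions $\phi$,
\begin{equation}
\bigl|\e^\theta\phi^\theta-\e\phi\bigr|\leq\frac CL.
\label{approxstable}
\end{equation}
\end{lemma}
\textbf{Proof.} Relabel the sites of the asymptotic Gibbs measure $G$ by $\mathbb Z$. The marked clauses form a compact subset of a finite-dimensional space. Let $\theta_1,\ldots,\theta_K$ be a $1/L$-net of this set in the supremum norm, and let $n_1,\ldots,n_K$ be i.i.d.\ uniform on $\{1,\ldots,L\}$ and independent of $G$.

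Start with the chain in which $x_0=(G,n_1,\ldots,n_K)$, the variables $x_1,\ldots,x_{L-1}$ are constant, and $x_L=\sigma$ is sampled from $G$. Insert $n_k$ copies of $\theta_k$ for each $k$, every copy with its own signs and on its own negative site. Let $\X_L$ be the resulting chain, with the spins at the positive sites. It is clearly symmetric.

Before the tilt, all the measures $G_\alpha$ are equal to $G$. So, by (i) and (ii), the law $\mu(\X_L)$ is generated by the positive sites of the measure proportional to
$$
\Bigl(\sum_\alpha v_\alpha\,\e'e^{\Theta_\alpha(\sigma)}\Bigr)G(d\sigma).
$$
Here $\Theta_\alpha$ is the sum of the inserted clauses, evaluated at the signs on the path to $\alpha$, and $\e'$ averages the signs of level $L$. The logarithm of the bracket is a random clause on finitely many negative sites, and it is independent of $G$. By (\ref{stable}), $\mu(\X_L)=\mu$.

By exchangeability of the sites of $G$, inserting $\theta_k$ at the site $1$ has the same effect on the law of an outer expression as replacing $n_k$ by $n_k+1$. This changes the law of $n_k$ by $1/L$ in total variation, which proves (\ref{approxstable}) for $\theta_k$. If $\|\theta-\theta_k\|_\infty\leq1/L$ then, by (\ref{density}), each conditional expectation changes by $O(1/L)$ when $\theta_k$ is replaced by $\theta$. This proves (\ref{approxstable}) in general.
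\qed

The next lemma turns this statement about expectations into an estimate in $L^2$.

\begin{lemma}\label{LemKey}
Let $0\leq s<L$. Suppose that the marked clause $\theta$ uses no signs at the levels $0,\ldots,s$ and fewer than $L$ signs at each other level. Then, for the value $Y$ of any outer expression in $\X_L$,
$$
\bigl\|\e_{[s]}^\theta Y-\e_{[s]}Y\bigr\|_2\leq\frac C{\sqrt L}.
$$
\end{lemma}
\textbf{Proof.} First suppose that $Y$ is a product of factors with levels greater than $s$. Put $y_0=\e_{[s]}Y$ and $y_1=\e^\theta_{[s]}Y^\theta$. We claim that
\begin{equation}
\e(y_1-y_0)^2\leq\frac CL.
\label{key}
\end{equation}
Let $\eta\in\{0,1\}$ be a fair coin made from an unused sign. We insert the marked clause $\eta\theta$ in two ways, with the coin at level $s$ or at level $s+1$, and apply (\ref{approxstable}) to the expression $(\e_{[s]}Y)^2$. In both cases, the chain after level $s+1$ is tilted by $\theta$ if $\eta=1$ and is not tilted if $\eta=0$.

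Let $\Phi=\Phi_s$ be defined by (\ref{Phi}) for $\theta$ itself. It depends only on $x_0,\ldots,x_s$, and $|\Phi|\leq1$. For $m\in[0,1]$, put
$$
p(m)=\frac{e^{m\Phi}}{1+e^{m\Phi}},\qquad\Psi(m)=\frac1m\log\frac{1+e^{m\Phi}}2,\qquad\Psi(0)=\frac\Phi2.
$$
Run the recursion (\ref{Phi}) from the value $\Psi(m)$ at level $s$, and let $D(m)$ be the resulting tilted density of $(x_0,\ldots,x_s)$, so that $D(m)=1$ if $s=0$. The functions $p$ and $\Psi$ are Lipschitz in $m$ with absolute constants. As in (\ref{density}), it follows that the same is true of $D$, and that $e^{-2}\leq D\leq e^2$.

Suppose that the coin is at level $s$. Averaging over it shows that $(x_0,\ldots,x_s)$ has tilted density $D(m_s)$ and that, given these variables, $\eta=1$ with probability $p(m_s)$. The tilted value of $\e_{[s]}Y$ is $y_\eta$. Therefore,
\begin{equation}
\e D(m_s)\bigl[p(m_s)y_1^2+(1-p(m_s))y_0^2\bigr]=\e y_0^2+O(1/L).
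\label{coinA}
\end{equation}
Now suppose that the coin is at level $s+1$. Then (\ref{Phi}) gives the value $\Psi(m_{s+1})$ at level $s$, and the coin is averaged inside the tilted value of $\e_{[s]}Y$. Therefore,
\begin{equation}
\e D(m_{s+1})\bigl[p(m_{s+1})y_1+(1-p(m_{s+1}))y_0\bigr]^2=\e y_0^2+O(1/L).
\label{coinB}
\end{equation}
Replacing $m_{s+1}$ by $m_s$ in (\ref{coinB}) costs $O(1/L)$. Subtracting from (\ref{coinA}), we get
$$
\e D(m_s)\,p(m_s)(1-p(m_s))\,(y_1-y_0)^2\leq\frac CL.
$$
The coefficient of $(y_1-y_0)^2$ is bounded below by an absolute constant, so (\ref{key}) follows.

Next, consider any outer factor $Z=\e_{[j]}Y'$. If we freeze the signs at the levels $0,\ldots,j$, then $\theta$ becomes a marked clause to which (\ref{key}) applies with $j$ in place of $s$. Averaging over the frozen signs gives $\|Z^\theta-Z\|_2\leq C/\sqrt L$. By the normal form, the same bound holds for every outer expression $Z$. We apply it to $Z=\e_{[s]}Y$ and to $Z=Y$, and use (\ref{density}):
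$$
\bigl\|\e^\theta_{[s]}Y-\e_{[s]}Y\bigr\|_2\leq\bigl\|\e^\theta_{[s]}Y^\theta-\e_{[s]}Y\bigr\|_2+e^2\|Y^\theta-Y\|_2\leq\frac C{\sqrt L}.
$$
This finishes the proof.
\qed

We now differentiate in the clause. In any filtered array, put
\begin{equation}
I_s(Z)=Z-s\,\e_sZ-\int_s^1\e_uZ\,du.
\label{Is}
\end{equation}
Note that $\e_sI_s(Z)=0$, and that $I_s(Z)=0$ if $Z$ is $\F_s$-measurable. Let $B$ be a binary tree with indicators $\chi_a$ at its leaves, and let $\phi_B$ be the expression (\ref{phi}) for $X=\sigma_1$. Let $t(B)$ be the time of the root, with $t(B)=1$ for a leaf. For $s\leq t(B)$, $s<1$, define $J_s(B)=I_s(\phi_B)$ if $B$ is a leaf, and otherwise
\begin{equation}
J_s(B)=I_s(\phi_B)+J_t(B_1)\,\e_t\phi_{B_2}+J_t(B_2)\,\e_t\phi_{B_1},\qquad t=t(B),
\label{Js}
\end{equation}
where $B_1,B_2$ are the two subtrees of the root. By induction, $\e_sJ_s(B)=0$.

Fix the shape of $B$. A box $Q=\prod_b[l_b,l_b')$ of times of the internal vertices is \emph{admissible above $s$} if all its intervals lie in $(s,1)$ and the interval of each vertex lies to the left of the intervals of its descendants. When $B$ is a leaf, integration over $Q$ is omitted.

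\begin{lemma}\label{LemJ}
Fix $s\in[0,1)$, an outer expression $Y$ with given times, and a box $Q$ admissible above $s$. Then, in the chains $\X_L$,
$$
\lim_{L\to\infty}\Bigl\|\e_s\Bigl[Y\int_QJ_s(B)\,dt\Bigr]\Bigr\|_2=0.
$$
\end{lemma}
\textbf{Proof.} In a chain, $I_s$ and $J_s(B)$ depend only on the levels of the times involved. So in this proof we index them by levels, and $s$ stands for $\lfloor Ls\rfloor$. In particular,
$$
I_j(Z)=Z-m_j\e_{[j]}Z+\delta\sum_{i=j}^{L-1}\e_{[i]}Z,\qquad\delta:=-\frac1L.
$$
Number the leaves of $B$ from left to right by $1,\ldots,k$. For each internal vertex $b$, choose one leaf in each of its two subtrees, $a_b$ and $a_b'$, and a separate sign $\eps_b$ located at a level $j_b>s$. Put
$$
\xi_a=\chi_a(\sigma_1)\prod_{b:\,a\in\{a_b,a_b'\}}\eps_b,\qquad\theta=\sum_{a\leq k}z_a\xi_a,\qquad
g(z)=e^{m_s\Phi_s}\,\e^\theta_{[s]}\tilde Y,
$$
where $z\in[0,1/k]^k$ and $\tilde Y=Y-\e_{[s]}Y$. For $L>k$, Lemma \ref{LemKey} gives $\|g(z)\|_2\leq C/\sqrt L$.

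\smallskip
\emph{Step 1: the derivatives of $g$.} Consider a finite union of paths from a common vertex at level $s$ to level $L$, and run the chain along it, with conditionally independent continuations at each branching. The tilted density of this sample, multiplied by $e^{m_s\Phi_s}$, is $\exp\sum_wc_w\Phi(w)$. Here the sum is over all vertices $w$, and $\Phi(w)$ is the function $\Phi_j$ evaluated at the vertex $w$ of level $j$. The coefficients are
$$
c_w=1\ \mbox{ if }j=L,\qquad c_w=m_j-k_wm_{j+1}\ \mbox{ if $w$ has $k_w\geq1$ children}.
$$
In particular, $c_w=\delta$ at a vertex with one child. If there are $n$ endpoints, then $\sum_w|c_w|=2n-m_s$ by telescoping.

Differentiating (\ref{Phi}) gives $\partial\Phi_j/\partial z_a=\e^\theta_{[j]}\xi_a$. Hence the derivative in $z_a$ of $e^{m_s\Phi_s}$ times a tilted expectation is a sum over $w$ of terms of the same form. In the term of $w$, we attach a new path at $w$ and multiply by $c_w$ and by the value of $\xi_a$ at the endpoint of the new path. If $w$ is itself an endpoint, we use the value of $\xi_a$ at $w$.

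We start from the single path that carries $\tilde Y$, which we call the \emph{spine}, and iterate. One consequence is that all derivatives of $g$ of order at most $k+1$ are bounded by $C$. Comparing $g':=\partial_1\cdots\partial_kg(0)$ with the finite difference of step $h$, we get $\|g'\|_2\leq C(h+h^{-k}L^{-1/2})$ for all $h\leq1/k$. Therefore $\|g'\|_2\to0$.

Another consequence is that $g'$ is a sum over \emph{placements} of the leaves $1,\ldots,k$, attached in this order. Each term is the product of the coefficients $c_w$ times the untilted expectation $\e_{[s]}[\tilde Y\prod_a\xi_a]$. Averaging over $\eps_b$ gives the indicator that the paths of $a_b$ and $a_b'$ share their vertex at level $j_b$.

Take the alternating sum of $g'$ over the $2^{k-1}$ choices $j_b\in\{\lceil Ll_b\rceil,\lceil Ll_b'\rceil\}$. It retains the placements in which, for every $b$, the last common vertex of $a_b$ and $a_b'$ has a level $t_b$ with $t_b/L\in[l_b,l_b')$. Since $Q$ is admissible, induction from the leaves shows that these conditions force the $k$ paths to branch exactly as $B$ does, at the levels $(t_b)$.

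\smallskip
\emph{Step 2: the sum over placements.} Fix these levels, and give a leaf the level $L$. For $j\leq t(B)$, consider the placements of $B$ in which all $k$ paths pass through the vertex of the spine at level $j$. Let $N_j(B)$ be the sum over these placements of the product of the coefficients times the conditional expectation of $\prod_a\chi_a(\sigma_1^a)$ given the spine. We claim that, for $j<L$,
\begin{equation}
N_j(B)=\delta^{k-1}\bigl(J_j(B)+m_j\e_{[j]}\phi_B\bigr).
\label{Nj}
\end{equation}
Suppose that the first leaf is attached to the spine at a level $j<t(B)$. Since $B$ is binary, each later leaf must then be attached at a uniquely determined vertex with one child. This gives
\begin{equation}
N_j(B)=N_{j+1}(B)+\delta^k\,\e_{[j]}\phi_B,\qquad j<t(B).
\label{Nrec}
\end{equation}
For a leaf, $N_L(B)=\phi_B$, and (\ref{Nj}) follows.

Otherwise, let $t=t(B)$, let $B_1,B_2$ have $k_1,k_2$ leaves, and write $u_a=\e_{[t]}\phi_{B_a}$. Let $w$ be the vertex of the spine at level $t$. In a placement counted by $N_t(B)$, each of $B_1,B_2$ either follows the spine to level $t+1$ or starts a new child of $w$, and they cannot both follow the spine. The three remaining cases give
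$$
N_t(B)=N_{t+1}(B_1)\,\delta^{k_2}u_2+\delta^{k_1}u_1\,N_{t+1}(B_2)+\delta^{k_1}u_1\,(m_t-2m_{t+1})\,\delta^{k_2-1}u_2.
$$
By the induction hypothesis and (\ref{Nrec}), $N_{t+1}(B_a)=\delta^{k_a-1}(J_t(B_a)+m_{t+1}u_a)$. Substituting,
$$
N_t(B)=\delta^{k-1}\bigl(J_t(B_1)u_2+J_t(B_2)u_1+m_tu_1u_2\bigr).
$$
Since $\phi_B=u_1u_2$ and $I_t(\phi_B)=0$, this is (\ref{Nj}) for $j=t$. The case $j<t$ follows from (\ref{Nrec}).

\smallskip
Finally, $\e_{[s]}\tilde Y=\e_{[s]}J_s(B)=0$. So, by (\ref{Nj}), the alternating sum in Step 1 equals
$$
\delta^{k-1}\sum_{(t_b)}\e_{[s]}\bigl[YJ_s(B)\bigr].
$$
Up to a sign and an error $O(1/L)$, this is the quantity in the statement. We showed in Step 1 that it tends to zero in $L^2$.
\qed

\section{From chains to the Gibbs measure}\label{Sec5}

Apply Lemma \ref{LemComp} to the chains $\X_L$, and let $\X$ be the limit. It is symmetric and its filtration is right-continuous. By (\ref{muX}) and the boundedness of the density (\ref{BS}), $\mu(\X)=\mu$. The following lemma says that the sites of $\X$ are conditionally independent at all times.

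\begin{lemma}\label{LemInd}
Let $\phi=\phi_A$ be the expression (\ref{phi}) for any tree $A$ and $X=\sigma_i$. Let $Y$ be any expression that does not involve the site $i$. Then, in $\X$,
\begin{equation}
\e_s(\phi Y)=\e_s\phi\;\e_sY\quad\mbox{for all }s\in[0,1).
\label{indep}
\end{equation}
\end{lemma}
\textbf{Proof.} By symmetry, we can take $i=1$. First let $A=B$ be binary. Fix its shape and a box $Q$ with rational endpoints that is admissible above some time. Integrate
\begin{equation}
\e\Bigl(\e_s\Bigl[Y\int_QJ_s(B)\,dt\Bigr]\Bigr)^2
\label{square}
\end{equation}
over the times in $Y$ and over all $s$ above which $Q$ is admissible. By (\ref{Is}) and (\ref{Js}), the result is a finite sum of integrals of expectations of expressions against bounded weights. So it converges along the subsequence of Lemma \ref{LemComp}. By Lemma \ref{LemJ} and dominated convergence, its value in $\X$ is zero.

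Thus (\ref{square}) vanishes for almost all values of $s$ and of the times in $Y$. By right-continuity, it vanishes for all of them. Dividing by the volume of $Q$ and shrinking $Q$ from the right to the given times of $B$, we obtain
\begin{equation}
\e_s\bigl[YJ_s(B)\bigr]=0\quad\mbox{for all binary trees $B$ and all }s<t(B).
\label{YJ}
\end{equation}
If $B$ is not a leaf, apply (\ref{YJ}) also to $B_1$ and $B_2$ at the time $t=t(B)$. It shows that the last two terms in (\ref{Js}) contribute nothing to (\ref{YJ}). Since $I_s(\phi)=0$ for $s\geq t(B)$, we conclude that
\begin{equation}
\e_s\bigl[YI_s(\phi)\bigr]=0\quad\mbox{for all }s\in[0,1).
\label{YI}
\end{equation}

Fix $s$ and a bounded $\F_s$-measurable variable $V$. For $u\in[s,1)$, put
$$
\gamma(u)=\e\bigl[VY(\phi-\e_u\phi)\bigr],\qquad\Gamma(u)=\int_u^1\gamma(w)\,dw.
$$
By (\ref{Is}), the identity (\ref{YI}) at time $u$ gives $u\gamma(u)+\Gamma(u)=0$. Hence $\Gamma(u)/u$ is constant on $(s,1]$, and this constant is $\Gamma(1)=0$. So $\gamma=0$ on $(s,1)$, and $\gamma(s)=0$ by right-continuity. This is (\ref{indep}).

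For a general tree, replace each vertex with time $t$ and $k$ children by a string of binary vertices with times $t,t+\eps,\ldots,t+(k-2)\eps$. By right-continuity, the resulting expressions converge to $\phi_A$ in $L^2$ as $\eps\downarrow0$, and (\ref{indep}) is preserved in the limit.
\qed

\noindent
\textbf{Proof of Theorem \ref{Th1} and Corollary \ref{Cor1}.} In view of Lemma \ref{LemEasy}, it remains to represent a stable law $\mu$. Let $\phi_A^i$ be the expression (\ref{phi}) for the spin $\sigma_i$ and the indicators $(\chi_{i,\ell})_\ell$. By Lemma \ref{LemInd} and induction on $A$, we have $\phi_A^{\rm joint}=\prod_{i\leq d}\phi_A^i$ in $\X$. One more application of the lemma, with $s=0$, turns (\ref{muX}) into
\begin{equation}
\int\prod_{i\leq d}\prod_{\ell\leq n}\chi_{i,\ell}(\sigma_i^\ell)\,d\mu=\e_U\,\e\prod_{i\leq d}\e_0\,\phi^i_{U_n}.
\label{final}
\end{equation}
Given $r$, take $L=r+1$ and $\GG_j=\F_{j/L}$ for $j<L$. By Lemma \ref{LemRound}, replacing each $\phi^i_{U_n}$ by its rounded version $\bar\phi^i_{U_n}$ changes (\ref{final}) by at most $C(n,d)/\sqrt r$.

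Let $\Lambda_0^i,\ldots,\Lambda_r^i$ be the nested laws of $\sigma_i$ with respect to $\GG_0,\ldots,\GG_r$. As we saw in Section \ref{Sec3}, $\e_0\bar\phi^i_{U_n}$ is the expectation obtained by running the chain of nested laws along the rounded tree, starting from $\Lambda_0^i$. So the rounded right side of (\ref{final}) describes the following array: sample $(\Lambda_0^i)_{i\geq1}$, and then run these chains along the RPC, independently for different sites.

The sequence $(\Lambda_0^i)$ is exchangeable, by the last part of Lemma \ref{LemComp}. By de Finetti's theorem, it can be generated as a function of $(\omega_*,\omega_*^i)$. Generating the later steps from the variables $\omega_\beta^i$, we obtain (\ref{MPh}). This proves Corollary \ref{Cor1}.

Given $\omega_*$, the array (\ref{MPh}) has an $r$-RSB law. Letting $r\to\infty$, we see that $\mu$ is a limit of mixtures of elements of $\MP$. Since $\MP$ is compact, the set of these mixtures is closed, and it contains $\mu$.
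\qed

\section{Random regular graphs}\label{Sec6}

Let $T_{\rm v}$ and $T_{\rm e}$ be the maps $T_\theta$ for the clauses $\theta^{\rm v}$ and $\theta^{\rm e}$ in (\ref{clSG}) or (\ref{clHC}), and define $f_{\rm v}$ and $f_{\rm e}$ similarly, so that $\PP=f_{\rm v}-\frac\Delta2f_{\rm e}$. We use the variational formulas of Coja-Oghlan and Perkins (Theorems 1.3 and 1.4 in the arXiv version of \cite{CP}). In our notation they state that, for both models and all $\Delta\geq3$,
\begin{equation}
F:=\lim_{N\to\infty}\frac1N\e\log Z_N=\min\bigl\{\PP(\mu)\ \bigr|\ \mu\in\M,\ T_{\rm v}\mu=T_{\rm e}\mu=\mu\bigr\}.
\label{CP}
\end{equation}

Let us explain the translation. In \cite{CP} the minimum is over distributions of kernels $[0,1]^2\to[0,1]$, identified when their cut distance is zero. Sampling rows and columns identifies these distributions with the elements of $\M$ (see Theorem 1.8 in \cite{CH}). Under this identification, their reweighting by $a$ vertices and $b$ edges is $T_{\rm v}^aT_{\rm e}^b$. For the spin glass, we have restored a factor $2\cosh\beta J$ on each edge. For the hard-core model, their kernels take values in $[0,\kappa]$, and we have divided them by $\kappa$. (The edge term of their hard-core functional is printed with a plus sign in the arXiv version. This is a misprint: the sign is minus, as in their spin glass functional.)

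\medskip\noindent
\textbf{Proof of Theorem \ref{Th3}.} Every element of $\MP$ is stable, so it is admissible in (\ref{CP}). This gives $F\leq\min_{\MP}\PP$.

For the opposite inequality, let ${\cal K}$ be the set of minimizers in (\ref{CP}). It is nonempty, compact and convex. Take $\mu\in{\cal K}$ and any clause $\theta$. By (\ref{commute}), the law $T_\theta\mu$ is fixed by $T_{\rm v}$ and $T_{\rm e}$, and
$$
f_{\rm v}(T_\theta\mu)=f_{\rm v}(\mu)+f_\theta(T_{\rm v}\mu)-f_\theta(\mu)=f_{\rm v}(\mu).
$$
The same holds for $f_{\rm e}$, so $T_\theta{\cal K}\subseteq{\cal K}$. The maps $T_\theta$ are continuous and affine, and they commute. By the Markov-Kakutani theorem, they have a common fixed point $\mu\in{\cal K}$. By Theorem \ref{Th1}, $\mu$ is a mixture of M\'ezard-Parisi laws, and therefore
$$
F=\PP(\mu)=\int\PP(\mu')\,\rho(d\mu')\geq\min_{\MP}\PP.
$$
Since $\PP$ is continuous and the finite-RSB laws are dense in $\MP$, this minimum is also the infimum over finite-RSB laws.

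Finally, let $a_N$ be the independence number of the graph. For $\lambda>1$, we have $\lambda^{a_N}\leq Z_N\leq2^N\lambda^{a_N}$, so
$$
\limsup_{N\to\infty}\frac{\e a_N}N\leq\frac{\min_{\MP}\PP_\lambda}{\log\lambda}\leq\liminf_{N\to\infty}\frac{\e a_N}N+\frac{\log2}{\log\lambda}.
$$
Taking the infimum over $\lambda>1$ finishes the proof.
\qed

\end{document}
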